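\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\vnoin}{\vspace{0.1in}\noindent}
\newcommand{\one}{\mathbf 1}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\bit}{bit}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Ex}{\mathbf E}

\begin{document}

\title{On the Power and the Necessity of Randomization\\ in Multi-Unit Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dobzinski and Dughmi gave an FPTAS for multi-unit auctions that is truthful in expectation. We construct one that is \emph{universally} truthful. With $n$ bidders and $m$ items, its expected running time is $\poly(n,\log m,\frac1\epsilon)$. The best universally truthful mechanism known before was a PTAS, due to V\"ocking.

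We then rule out both natural ways of strengthening this result. (1) Every deterministic truthful mechanism whose approximation ratio is a constant smaller than $2$ needs $\Omega(m)$ communication. The ratio $2$ is tight, and the bound removes the scalability assumption of Dobzinski and Nisan. (2) No universally truthful FPTAS runs in polynomial time for every outcome of its coins. Hence, under worst-case time bounds, truthfulness in expectation is strictly more powerful than universal truthfulness in ordinary multi-unit auctions.
\end{abstract}

\section{Introduction}

\subsubsection*{Background and Our Results}

How much welfare does an efficient algorithm lose by being truthful? The answer may depend on which of three guarantees is required:
\begin{itemize}
\item \textbf{Deterministic Truthfulness:} The mechanism tosses no coins, and lying never helps.
\item \textbf{Universal Truthfulness:} Lying does not help even a bidder who sees the coins in advance.
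\item \textbf{Truthfulness in Expectation:} Lying does not help on average over the coins.
\end{itemize}
Dobzinski and Dughmi \cite{DD09} showed that multi-unit auctions admit an FPTAS with the last and weakest guarantee. This paper determines how far their theorem can be strengthened.

\vnoin\textbf{Theorem:} There is a universally truthful mechanism for multi-unit auctions with expected welfare at least $(1-\epsilon)\OPT$ and expected running time $\poly(n,\log m,\frac1\epsilon)$.

\vnoin One would most like to dispense with the coins altogether. This is impossible, even if we settle for much less than an approximation scheme.

\vnoin\textbf{Theorem:} For every constant $c<2$ and all large $m$, a deterministic truthful $c$-approximation mechanism for multi-unit auctions must communicate at least $m-1$ bits.

\vnoin The running time in the first theorem is bounded in expectation, while that of \cite{DD09} is bounded always. This difference is also unavoidable.

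\vnoin\textbf{Theorem:} There is a constant $\delta_0>0$ such that, for all large $m$, a universally truthful mechanism with expected welfare at least $(1-\delta_0/\log^5m)\OPT$ must communicate at least $m/2$ bits for some input and some outcome of its coins.

\vnoin Both lower bounds hold for two bidders whose values are integers of $O(\log m)$ bits.

\subsubsection*{Multi-unit Auctions}

A seller divides $m$ identical items among $n$ bidders with arbitrary monotone valuations, and aims to maximize the total value. Since $m$ is written in binary, an efficient algorithm is one that takes $\poly(n,\log m)$ steps.

For single-minded bidders a deterministic truthful FPTAS is known \cite{BKV05}. For general valuations, Lavi and Swamy \cite{LS05} obtained a ratio of $2$ with truthfulness in expectation, and Dobzinski and Nisan \cite{DN10} obtained the same ratio deterministically. Then came the FPTAS of \cite{DD09}, and V\"ocking's universally truthful scheme \cite{V12}, whose running time is polynomial for each fixed $\epsilon$ but is not polynomial in $\frac1\epsilon$.

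Earlier lower bounds of $2$ for deterministic mechanisms all need an extra hypothesis: that the mechanism is maximal in range \cite{DN10}, that it always allocates every item \cite{LMN03,DS08}, or that it is \emph{scalable}, meaning that multiplying all values by a constant does not change the allocation \cite{DN11}. Dobzinski and Nisan \cite{DN11} name the removal of scalability as their main open problem. We remove it from their communication lower bound; we do not extend their full characterization. The separation between the two randomized notions in \cite{DD09} is for a variant of the problem in which some allocations are forbidden. Ours is for the problem itself, although at a much finer approximation ratio.

\subsubsection*{Main Result I: A Universally Truthful FPTAS}

Each bidder is offered VCG prices that are computed from slightly \emph{inflated} valuations of the others. Different bidders thus face different optimization problems, as in V\"ocking's subjective VCG \cite{V12}. V\"ocking reconciles these problems through a consensus on the scale of the values. We need no consensus. Inflation raises every marginal value, so each bidder demands at most what he would get if everyone were inflated, and the demands always fit together. Random weights on the bidders ensure that little value is wasted.

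The inflation is chosen to make \emph{exact} optimization easy. We write each value in binary and perturb the place values of the digits at random. At every precision, only a constant expected number of digit patterns are then close to optimal, and the optimum can be found one digit at a time. Random perturbations were used to speed up truthful mechanisms by Dughmi and Roughgarden \cite{DR10} and in \cite{V12}, building on smoothed analysis \cite{BV06}. Our counting argument is a relative of the isolation lemma \cite{MVV87}, and is close to Ta-Shma's proof of it \cite{T15}.

\subsubsection*{Main Result II: Deterministic Mechanisms Cannot Beat 2}

As in \cite{DN11}, we study prices, beginning with valuations that have two steps. If the first steps of the two bidders have similar heights, a ratio better than $2$ leaves only three outcomes. We locate the point at which the three outcomes meet, and show that all such points lie near one increasing curve. This forces the prices to be nearly linear, which takes the place of scalability. It follows that the mechanism presents $2^{m-1}$ very different menus. Following Dobzinski's taxation framework \cite{D16}, we conclude that it communicates many bits.

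\subsubsection*{Main Result III: Expected Running Time is Necessary}

We hide the optimal division of the items inside valuations that are noisy at every scale. Truthfulness implies that a bidder overshoots this division about as often as he undershoots it. Feasibility implies that when one bidder takes too much, the other takes too little. Together these facts transfer precision from each scale to the next. At the smallest scale precision is automatic, and at the largest it requires exponentially many menus.

\subsubsection*{Open Questions}

The third theorem shows that worst-case time must be exponential in $\epsilon^{-1/5}$. We have not optimized this exponent, and we do not know the right one. Our lower bounds concern black-box valuations. It would also be interesting to prove a deterministic bound of $2$ for succinctly described valuations, under a complexity assumption.

\section{Preliminaries}

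\subsection{The Setting}

Bidder $i$ has a non-decreasing valuation $v_i:\{0,\dots,m\}\to\mathbb R_{\ge0}$ with $v_i(0)=0$. An allocation consists of non-negative integers $s_1,\dots,s_n$ whose sum is at most $m$. Its welfare is $\sum_iv_i(s_i)$, and $\OPT$ is the largest possible welfare. A $c$-approximation always achieves welfare at least $\OPT/c$.

Our algorithm uses only value queries, which return $v_i(s)$ for given $i$ and $s$. A query, a comparison, or an arithmetic operation counts as one step. For rational values, all numbers computed have length polynomial in the parameters and in the length of the values.

The lower bounds allow arbitrary communication protocols whose transcript determines the allocation. They use two bidders, Alice with valuation $u$ and Bob with valuation $v$; further bidders can be given zero valuations. The mechanism need only be defined, truthful and approximately optimal on integer valuations bounded by $W=m^8$. A value query then conveys $O(\log m)$ bits.

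\subsection{Truthfulness and Menus}

A mechanism maps reported valuations to an allocation and payments. A bidder's \emph{profit} is his value minus his payment. A deterministic mechanism is \emph{truthful} if, whatever the others report, reporting the true valuation maximizes profit. A randomized mechanism is \emph{universally truthful} if every fixing of its coins gives a truthful mechanism.

We use the taxation principle in the following form. In a truthful two-bidder mechanism, each $v$ determines a non-decreasing \emph{menu} $P_v:\{0,\dots,m\}\to[0,\infty]$ with $P_v(0)=0$, such that Alice's bundle always maximizes $u(s)-P_v(s)$. To obtain $P_v(s)$, take the least payment at which Alice can get at least $s$ items against $v$, and subtract the least payment she can make at all. We measure profits with respect to this normalized menu. Bob's menu is denoted by $Q_u$.

The next lemma adapts an argument of Dobzinski \cite{D16} to our domain.

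\begin{lemma}\label{lem:menus}
Suppose a deterministic truthful mechanism communicates at most $C$ bits. Then Bob's valuations can be divided into at most $2^C$ classes so that, for $v,v'$ in the same class and every $s$,
\[|\min(W,P_v(s))-\min(W,P_{v'}(s))|\le1 .\]
\end{lemma}
\begin{proof}
Define the valuation $u_v(s)=\min(W,\max(0,\lceil P_v(s)\rceil-1))$, and classify $v$ by the transcript on $(u_v,v)$. On this input every bundle of positive price has negative profit. So Alice gets a bundle $s_0$ with $P_v(s_0)=u_v(s_0)=0$. If $v'$ is in the same class, the rectangle property of protocols shows that she gets $s_0$ on $(u_v,v')$ too. Her best profit there is thus at most $0$, and $u_v\le P_{v'}$. Hence $\min(W,P_v)\le u_v+1\le\min(W,P_{v'})+1$. Now exchange $v$ and $v'$.
\end{proof}

The next three sections are independent, and each has its own notation.

\section{A Universally Truthful FPTAS for Multi-Unit Auctions}

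\begin{theorem}\label{thm:fptas}
For every $\epsilon\in(0,1)$ there is a universally truthful mechanism that, on every input, has expected welfare at least $(1-\epsilon)\OPT$ and computes its allocation and payments in expected time $\poly(n,\log m,\frac1\epsilon)$. For every outcome of the coins, each payment lies between $0$ and the bidder's reported value for his bundle.
\end{theorem}

We first define the inflation. We then describe the mechanism and analyze its incentives and welfare, and finally implement it efficiently.

\subsection{Inflated Valuations}

Set
\[T=\lceil4n/\epsilon\rceil,\qquad K=1+\lceil\log_2(4mT^3)\rceil,\qquad R=nK,\qquad \rho=\frac1{8RKT^3}.\]
The coins of the mechanism are the following independent uniform variables:
\[\alpha_i\in\{1+t/T^2: t=0,\dots,T-1\},\qquad r_{i,b}\in\{0,\dots,R-1\}\qquad(1\le i\le n,\ 0\le b<K).\]
Write $M_i=v_i(m)$, and call bidder $i$ \emph{active} if $M_i>0$. Let $\bit_b(y)$ be the coefficient of $2^b$ in the binary expansion of $y$.

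\begin{definition}
For an active bidder $i$, let $\mu_i=\alpha_iM_i/2^{K-1}$. The \emph{code} of a bundle $s$ is $y_i(s)=\lfloor2^{K-1}v_i(s)/M_i\rfloor+s$. The \emph{inflated valuation} of $i$ is
\begin{equation}\label{eq:inflate}
\hat v_i(s)=\sum_{b=0}^{K-1}\mu_i2^b\bigl(1+\rho(Rb+r_{i,b})\bigr)\bit_b(y_i(s)).
\end{equation}
\end{definition}

The code is strictly increasing in $s$ and lies in $[0,2^K)$.

\begin{lemma}\label{lem:inflate}
The function $\hat v_i-\alpha_iv_i$ is strictly increasing and takes values in $[0,M_i/T^3]$.
\end{lemma}
\begin{proof}
Let $\gamma_b=\rho(Rb+r_{i,b})$, so that $0\le\gamma_0\le\dots\le\gamma_{K-1}\le\rho RK$. Let $f(s)\in[0,1)$ be the fractional part of $2^{K-1}v_i(s)/M_i$. Then
\[\hat v_i(s)-\alpha_iv_i(s)=\mu_i\bigl(s-f(s)\bigr)+\mu_i\sum_b2^b\gamma_b\bit_b(y_i(s)).\]
Both terms vanish at $s=0$, and the first is strictly increasing. The second is non-decreasing: adding $1$ to a code turns some digit $b$ on and all lower digits off, which changes the sum by $2^b\gamma_b-\sum_{b'<b}2^{b'}\gamma_{b'}\ge0$. Finally, as $\alpha_i\le2$, the two terms are bounded by $\mu_im\le M_i/(2T^3)$ and $\mu_i2^K\rho RK\le M_i/(2T^3)$.
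\end{proof}

\subsection{The Mechanism}

Let $H_i(k)$ be the largest total inflated value of an allocation of at most $k$ items to the active bidders other than $i$. The mechanism is as follows.
\begin{enumerate}
\item An inactive bidder gets $s_i=0$ items. An active bidder gets a bundle $s_i$ that maximizes $\alpha_iv_i(s)+H_i(m-s)$ over $0\le s\le m$.
\item Bidder $i$ pays $\bigl(H_i(m)-H_i(m-s_i)\bigr)/\alpha_i$.
\end{enumerate}
For the analysis, let $\vec o$ be an allocation to the active bidders that maximizes $\sum_i\hat v_i(o_i)$.

\begin{lemma}
For every outcome of the coins the mechanism is feasible and truthful, and the payment of bidder $i$ lies in $[0,v_i(s_i)]$.
\end{lemma}
\begin{proof}
The prices $(H_i(m)-H_i(m-s))/\alpha_i$ do not depend on the report of $i$. They are non-negative and vanish at $s=0$. Every bidder, active or not, gets a most profitable bundle at these prices. This gives truthfulness and the bounds on the payment.

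For an active bidder, $o_i$ maximizes $\hat v_i(s)+H_i(m-s)$, while $s_i$ maximizes $\alpha_iv_i(s)+H_i(m-s)$. Adding the two resulting inequalities gives $(\hat v_i-\alpha_iv_i)(o_i)\ge(\hat v_i-\alpha_iv_i)(s_i)$. By Lemma \ref{lem:inflate}, $s_i\le o_i$. So $\sum_is_i\le m$, however ties are broken.
\end{proof}

\begin{lemma}
The expected welfare is at least $(1-\epsilon)\OPT$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:inflate} and $M_i\le\OPT$,
\[\OPT\le\sum_i\hat v_i(o_i)\le\Bigl(1+\frac1T\Bigr)\sum_iv_i(o_i)+\frac{n}{T^3}\OPT .\]
Thus $\sum_iv_i(o_i)\ge(1-2n/T)\OPT$.

Fix an active bidder $i$ and all coins except $\alpha_i$. This fixes $H_i$. Let $s^t$ and $o^t$ be the values of $s_i$ and $o_i$ when $\alpha_i$ equals $a_t=1+t/T^2$. For $t\le T-2$, the optimality of $s^{t+1}$ and of $o^t$, together with Lemma \ref{lem:inflate}, gives
\begin{align*}
a_{t+1}v_i(s^{t+1})+H_i(m-s^{t+1})&\ge a_{t+1}v_i(o^t)+H_i(m-o^t),\\
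a_tv_i(o^t)+M_i/T^3+H_i(m-o^t)&\ge a_tv_i(s^{t+1})+H_i(m-s^{t+1}).
\end{align*}
Adding, we get $v_i(s^{t+1})\ge v_i(o^t)-M_i/T$. Average over $t$, and bound the one unmatched term $v_i(o^{T-1})$ by $M_i$. This yields $\Ex[v_i(s_i)]\ge\Ex[v_i(o_i)]-2M_i/T$. Summing over the bidders, the expected welfare is at least $(1-4n/T)\OPT$.
\end{proof}

\subsection{Finding the Optimum Digit by Digit}

Fix a bidder $i$, and let $S$ be the set of the other active bidders. For $g=\alpha_iv_i$ or $g\equiv0$, consider the problem of maximizing
\[\Psi(\vec x)=\sum_{j\in S}\hat v_j(x_j)+g\Bigl(m-\sum_{j\in S}x_j\Bigr)\]
over allocations $\vec x$ to $S$. With $g\equiv0$ the maximum is $H_i(m)$. With $g=\alpha_iv_i$, monotonicity of $g$ shows that the maximum is $\max_s(\alpha_iv_i(s)+H_i(m-s))$. A maximizer then provides $s_i=m-\sum_jx_j$ and $H_i(m-s_i)=\sum_j\hat v_j(x_j)$. So it suffices to solve $2n$ such problems exactly. We may assume $S\ne\emptyset$, and we condition on all the weights $\alpha_j$.

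A \emph{digit} is a pair $(j,b)$ with $j\in S$ and $0\le b<K$. Its \emph{size} is $\mu_j2^b$. List the digits by size, $d_1\ge\dots\ge d_D$, breaking ties by index. Note that $D\le R$. Let $r_q$ be the coin of the $q$th digit. The order does not depend on these coins.

The codes of an allocation $\vec x$ assign a bit to each digit. The resulting string in $\{0,1\}^D$ determines $\vec x$. For $p\in\{0,1\}^\ell$, let $\Psi(p)$ be the best value of an allocation whose string begins with $p$, or $-\infty$ if there is none. Let $\Psi^*$ be the overall maximum. Call $p$ \emph{promising} if $\Psi(p)>\Psi^*-\rho d_\ell$.

\begin{lemma}\label{lem:few}
For each $\ell$, the expected number of promising prefixes of length $\ell$ is less than $8$.
\end{lemma}
\begin{proof}
Fix $r_q$ for $q>\ell$. Formula \eqref{eq:inflate} defines $\Psi$ for every integer vector $r=(r_1,\dots,r_\ell)$, including vectors outside the support of the coins. Given $r\in\{0,\dots,R-1\}^\ell$ and a prefix $p$ that is promising under $r$, define $r'_q=r_q+1$ if $p_q=1$, and $r'_q=r_q-1$ if $p_q=0$.

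Let $p'\ne p$ be any other attainable prefix of length $\ell$. Passing from $r$ to $r'$ increases $\Psi(p)-\Psi(p')$ by $\sum_{q:p_q\ne p'_q}\rho d_q\ge\rho d_\ell$. So $p$ is the unique best prefix under $r'$. Therefore $r'$ determines $p$, and then $r$. The map $(r,p)\mapsto r'$ is thus an injection into $\{-1,\dots,R\}^\ell$, and the expectation is at most $(1+2/R)^\ell\le e^2<8$.
\end{proof}

\begin{lemma}\label{lem:estimate}
Given $p\in\{0,1\}^\ell$, in time $\poly(n,\log m,\frac1\epsilon)$ we can either find that $\Psi(p)=-\infty$ or compute a number $\tilde\Psi(p)\in(\Psi(p)-\rho d_\ell/2,\ \Psi(p)]$.
\end{lemma}
\begin{proof}
The prefix fixes some leading digits of each code. It therefore confines each $x_j$ to an interval, which we find by binary search. No allocation has prefix $p$ exactly when an interval is empty or the left endpoints sum to more than $m$.

The free digits of bidder $j$ have total size less than $2d_\ell$, so $\hat v_j$ varies by less than $4d_\ell$ on his interval. Round its increase over the left endpoint down to a multiple of $\rho d_\ell/(2n)$. This leaves $O(n/\rho)$ levels. Since $\hat v_j$ is increasing, binary search finds the smallest bundle on each level.

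The usual knapsack dynamic program now finds, for each of the $O(n^2/\rho)$ possible sums of levels, the least number $k$ of items that attains it. For each sum with $k\le m$, add $g(m-k)$ to the total rounded value, and return the best result. As $g$ is monotone, this is the exact optimum for the rounded valuations. Rounding loses less than $\rho d_\ell/2$ in total.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fptas}]
Only the running time remains. Start with a list that contains the empty prefix. For $\ell=1,\dots,D$, extend each listed prefix by $0$ and by $1$, and discard the unattainable extensions. Apply Lemma \ref{lem:estimate} to the rest, and keep those whose estimate is within $\rho d_\ell/2$ of the largest estimate.

A prefix of an optimal allocation has an estimate above $\Psi^*-\rho d_\ell/2$, and no estimate exceeds $\Psi^*$. By induction such a prefix is always kept. Consequently every kept prefix has value above $\Psi^*-\rho d_\ell$ and is promising. By Lemma \ref{lem:few}, the expected number of estimates is $O(D)$. At the end each listed string determines one allocation. We evaluate these exactly and take the best.
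\end{proof}

\section{Deterministic Mechanisms Cannot Beat 2}

\begin{theorem}\label{thm:det}
Fix $1\le c<2$. For all sufficiently large $m$, every deterministic truthful $c$-approximation mechanism for two bidders with integer values at most $m^8$ has communication complexity at least $m-1$.
\end{theorem}

Fix such a mechanism, and a constant $\theta\in(0,\frac1{10})$ with $c(1+3\theta)<2$. In this section hidden constants depend only on $c$. Let $Z=m^7$ and $E=m^5\log m$. All values we use are $O(Z)$, and hence lie in the domain. A \emph{window} is the set of integers in $[y,(1+2\theta)y]$ for some $y\in[m^5,2Z]$.

Let $\one_s$ be the valuation that equals $1$ on bundles of at least $s$ items and $0$ on smaller ones. A bidder \emph{sweeps} if he or she gets all $m$ items. For a pair $\pi=(s,t)$ with $s,t\ge1$ and $s+t\le m$, define
\[a_\pi(z)=P_{z\one_t}(m)-P_{z\one_t}(s),\qquad b_\pi(x)=Q_{x\one_s}(m)-Q_{x\one_s}(t).\]
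The approximation ratio forces Alice to sweep on $(2z\one_m,z\one_t)$. Hence $P_{z\one_t}(m)\le2z$ and $0\le a_\pi(z)\le2z$. Likewise $0\le b_\pi(x)\le2x$.

\subsection{Valuations with Two Steps}

Fix $\pi=(s,t)$, and consider the valuations
\begin{equation}\label{eq:twostep}
u=x\one_s+p\one_m,\qquad v=z\one_t+q\one_m,
\end{equation}
where $p,q\ge0$, and $x,z$ are within distance $2$ of a common window. Then $\OPT\ge x+z>c\max(x,z)$. So only three outcomes are possible: Alice sweeps, Bob sweeps, or there is a \emph{split}, in which Alice gets at least $s$ items and Bob at least $t$. For the same reason, Bob cannot sweep if $q=0$.

\begin{claim}\label{cl:twostep}
Let $x,z$ be within distance $1$ of a common window. If \eqref{eq:twostep} results in a split, then $p\le a_\pi(z+1)$. If Bob sweeps, then $q\ge b_\pi(x-1)$.
\end{claim}
\begin{proof}
A split implies $Q_u(t)\le z$. Replace $v$ by $(z+1)\one_t$. Bob can now make a positive profit, so he gets at least $t$ items. He cannot sweep, so the outcome is a split. Thus Alice weakly prefers some bundle in $[s,m-1]$ to $m$, which gives $p\le a_\pi(z+1)$.

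If Bob sweeps, Alice gets nothing, and so $P_v(s)\ge x$. Replace $u$ by $(x-1)\one_s$. Alice now gets fewer than $s$ items, so Bob still sweeps. He weakly prefers $m$ to $t$, which gives $q\ge b_\pi(x-1)$.
\end{proof}

\begin{definition}
A \emph{meeting point} is a point $\Gamma_\pi(x,z)=\bigl(x+a_\pi(z),\ z+b_\pi(x)\bigr)$, where $\pi$ is any pair and $x,z$ lie in a common window.
\end{definition}

\begin{lemma}\label{lem:chain}
No two meeting points $(X,Y)$ and $(X',Y')$ satisfy both $X'\ge X+6$ and $Y'\le Y-6$.
\end{lemma}
\begin{proof}
Suppose they do, and let $(X,Y)=\Gamma_\pi(x,z)$. Consider \eqref{eq:twostep} with $x+1$ and $z-1$ in place of $x$ and $z$, and with
\[p=\lfloor a_\pi(z)\rfloor+1,\qquad q=\max(0,\lceil b_\pi(x)\rceil-1).\]
Claim \ref{cl:twostep} excludes a split. Bob does not sweep, since $q=0$ or $q<b_\pi(x)$. So Alice sweeps on an input $(u,v)$ with $u(m)\le X+2$ and $v(m)\ge Y-2$. Symmetrically, Bob sweeps on an input $(u',v')$ with $u'(m)\ge X'-2$ and $v'(m)\le Y'+2$.

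Let $A=u(m)+1$ and $B=v'(m)+1$. Then $A<u'(m)$ and $B<v(m)$. Since $P_v(m)\le u(m)<A$, Alice sweeps on $(A\one_m,v)$. Bob gets nothing there, so $Q_{A\one_m}(m)\ge v(m)>B$. Symmetrically, $P_{B\one_m}(m)>A$. Hence nobody sweeps on $(A\one_m,B\one_m)$, and the welfare is $0$, a contradiction.
\end{proof}

\subsection{Prices are Nearly Linear}

\begin{lemma}\label{lem:linear}
For each pair $\pi$ there are $\alpha_\pi,\beta_\pi\in[0,O(1)]$ such that $a_\pi(z)=\alpha_\pi z+O(E)$ and $b_\pi(x)=\beta_\pi x+O(E)$ for all integers $x,z\in[m^5,2Z]$.
\end{lemma}
\begin{proof}
We omit the subscript $\pi$. By symmetry it suffices to treat $a$. Let $h=m^2$, and fix a window with parameter $y$. A \emph{$d$-increment} of a function $f$ is a difference $f(z+d)-f(z)$ with both arguments in the window.

Let $\mu=a(z_0+h)-a(z_0)$ be the smallest $h$-increment of $a$. The window contains at least $\theta y/h$ consecutive steps of length $h$, and $0\le a\le3y$ on it. So $\mu\le3h/\theta$. Lemma \ref{lem:chain}, applied to $\Gamma(x,z_0+h)$ and $\Gamma(x,z_0)$, gives $\mu>-6$. Set $d=\lceil\mu\rceil+6\ge1$. The same lemma, applied to $\Gamma(x,z_0+h)$ and $\Gamma(x+d,z_0)$, shows that
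\[\text{every $d$-increment of $b$ is greater than $h-6$.}\]
Let $d'=d+\lceil40/\theta\rceil$, and suppose that some $h$-increment $a(z_1+h)-a(z_1)$ is at least $d'+6$. The lemma, applied to $\Gamma(x+d',z_1)$ and $\Gamma(x,z_1+h)$, then shows that
\[\text{every $d'$-increment of $b$ is less than $h+6$.}\]
The window contains an interval of length $dd'=O(m^4)$. Computing the increase of $b$ over it in two ways gives $d'(h-6)<d(h+6)$. That is, $\lceil40/\theta\rceil(h-6)<12d\le36h/\theta+84$, which is false for large $m$. So all $h$-increments of $a$ in one window agree up to $O(1)$.

Now take the $O(\log m)$ windows with $y=m^5(1+\theta)^k\le2Z$. Consecutive ones share an $h$-increment, and every step of length $h$ that starts in $[m^5,2Z]$ lies in one of them. Hence all these increments equal $\alpha h+O(\log m)$ for a single $\alpha\in[0,O(1)]$. Sum them, starting from a point of $[m^5,m^5+h)$. This gives $a(z)=\alpha z+O(m^5+Z\log m/h)=\alpha z+O(E)$.
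\end{proof}

\begin{lemma}\label{lem:slope}
There is a number $\beta=\Theta(1)$ such that $b_\pi(x)=\beta x+O(E)$ for all pairs $\pi$ and all integers $x\in[m^5,2Z]$.
\end{lemma}
\begin{proof}
For $\kappa\in\{1,1+\theta\}$, let $r_{\pi,\kappa}=(1+\beta_\pi\kappa)/(\kappa+\alpha_\pi)=\Theta(1)$. Given $X\in[Z/2,Z]$, take $z=\lfloor X/(\kappa+\alpha_\pi)\rfloor$ and $x=\lfloor\kappa z\rfloor$. These lie in a common window, and Lemma \ref{lem:linear} gives
\[\Gamma_\pi(x,z)=\bigl(X+O(E),\ r_{\pi,\kappa}X+O(E)\bigr).\]
Do this for $(\pi,\kappa)$ with $X=Z/2$, and for $(\pi',\kappa')$ with $X=Z/2+C_1E$. For a large enough constant $C_1$, the second point lies at least $6$ to the right of the first. Lemma \ref{lem:chain} then yields $r_{\pi',\kappa'}\ge r_{\pi,\kappa}-O(E/Z)$.

So all these ratios are within $O(E/Z)$ of any one of them, which we call $\beta$. Thus $1+\beta_\pi\kappa=\beta(\kappa+\alpha_\pi)+O(E/Z)$ for both values of $\kappa$. Subtracting the two equations gives $\beta_\pi=\beta+O(E/Z)$, and the claim follows from Lemma \ref{lem:linear}.
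\end{proof}

\subsection{From Linear Prices to Many Menus}

\begin{proof}[Proof of Theorem \ref{thm:det}]
Let $\Delta=\lceil m^{5.5}\rceil$, so that $E=o(\Delta)$ and $m\Delta=o(Z)$. For $\sigma\in\{0,1\}^{m-1}$ define a valuation $v=v_\sigma$ by
\[v(0)=0,\qquad v(t)=Z+\Delta(t+\sigma_t)\ \ \text{for }1\le t<m,\qquad v(m)=\lfloor(1+\beta)Z\rfloor .\]
Fix $1\le s<m$, and let $x_s=(v(m)-v(m-s))/\beta=(1+o(1))Z$. We show that $P_v(s)=x_s+O(E)$.

Let Alice have valuation $x\one_s$ with $x=x_s+O(E)$. Then $\OPT\ge(2-o(1))Z$. So either Bob sweeps, or Alice gets at least $s$ items and Bob gets some $t\in[1,m-s]$. Every other outcome has welfare at most $(1+o(1))Z$. Since Bob's bundle maximizes his profit, Lemma \ref{lem:slope} gives, in the two cases respectively,
\begin{align*}
\beta x_s&=v(m)-v(m-s)\ge b_{(s,m-s)}(x)\ge\beta x-O(E),\\
\beta x_s&\le v(m)-v(t)\le b_{(s,t)}(x)\le\beta x+O(E).
\end{align*}
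The hidden constants here are those of Lemma \ref{lem:slope}. Let $C_2$ be a large enough constant. For $x=\lceil x_s+C_2E\rceil$ the first case is impossible, so Alice gets at least $s$ items and $P_v(s)\le x$. For $x=\lfloor x_s-C_2E\rfloor$ the second case is impossible, so she gets nothing and $P_v(s)\ge x$. This proves the estimate.

If $\sigma_t\ne\sigma'_t$, then the menus of $v_\sigma$ and $v_{\sigma'}$ at $s=m-t$ are both below $W$, and differ by at least $\Delta/\beta-O(E)>1$. The $2^{m-1}$ valuations $v_\sigma$ therefore lie in different classes of Lemma \ref{lem:menus}.
\end{proof}

\section{Expected Running Time is Necessary}

A universally truthful mechanism has \emph{worst-case communication} at most $C$ if, for every fixing of its coins, it communicates at most $C$ bits on every input.

\begin{theorem}\label{thm:worst}
There is a constant $\delta_0>0$ such that the following holds for all sufficiently large $m$. Consider a universally truthful mechanism for two bidders with integer values at most $m^8$. If its expected welfare is at least $(1-\delta_0/\log_2^5m)\OPT$ on every input, then its worst-case communication is at least $m/2$.
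\end{theorem}

In contrast, the truthful-in-expectation mechanism of \cite{DD09} achieves expected welfare $(1-\epsilon)\OPT$ and always makes $\poly(n,\log m,\frac1\epsilon)$ value queries. At this accuracy it communicates $\poly(\log m)$ bits.

It suffices to prove a bound of $m+1$ when $m+1$ is a power of $2$. Indeed, a mechanism for $m$ items yields one for $m'<m$ items with the same guarantees: run it on the valuations $u(\min(s,m'))$ and $v(\max(0,t-m+m'))$, and map the bundles back in the same way.

So let $N=m+1=2^L$. We rescale money so that values are multiples of $\omega=N^{-3}$. All values we use are $O(N)$ in the new units, and hence lie in the domain. Let $\delta$ be a small constant to be chosen, and let $L$ be large in terms of $\delta$. Let $\sigma,\lambda,\eta$ be the largest powers of $2$ with
\[\sigma\le\frac1{4(L+1)},\qquad\lambda\le\frac\delta{L^3},\qquad\eta\le\frac{\delta^2}{L^4}.\]
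Assume that the expected welfare is at least $(1-\epsilon)\OPT$ with $\epsilon=\delta^3/L^5$, and put $\tau=\delta/L$. Each of $L\lambda/\sigma$, $\eta/\lambda$, $\epsilon/\eta$ and $1/N$ is $O(\tau)$. In this section hidden constants are absolute, and in particular do not depend on $\delta$.

\subsection{The Hard Instances}

For each dyadic interval $I=[a,a+2^j]\subseteq[0,N]$, where $j\ge1$ and $2^j$ divides $a$, let $\Lambda_I(x)=\max(0,\min(x-a,a+2^j-x))$. Define a random function on $\{0,\dots,N\}$ by
\[F(x)=(1+\xi_0)x+\sum_I\xi_I\Lambda_I(x),\]
where the coefficients $\xi$ are independent and uniform among the multiples of $\omega$ in $[-\sigma,\sigma)$. Independently, choose a \emph{target} $z$ uniformly among the multiples of $1/N$ in $[0,N)$, and write $k=\lfloor z\rfloor$. Let
\[\phi_z(x)=\lambda\cdot\dist(z,[x,x+1]),\qquad G=F-\phi_z+\phi_z(0).\]
The function $\phi_z$ is convex, non-negative and $\lambda$-Lipschitz, and vanishes at $k$. Call a function $H$ \emph{admissible} if its values are multiples of $\omega$ and $\frac12\le H(x+1)-H(x)\le2$ for all $x$. Both $F$ and $G$ are admissible.

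\begin{lemma}\label{lem:hide}
The total variation distance between $(F,z)$ and $(G,z)$ is $O(\tau)$.
\end{lemma}
\begin{proof}
Fix $z$. Repeated interpolation at midpoints (the Faber--Schauder expansion) gives $\phi_z(x)=\phi_z(0)+c_0x+\sum_Ic_I\Lambda_I(x)$ on $\{0,\dots,N\}$. Here $c_0$ is the average slope of $\phi_z$, and $c_I$ is half the difference between its average slopes on the two halves of $I$. These numbers are multiples of $\lambda/N^2$, and hence of $\omega$. We have $|c_0|\le\lambda$. By convexity, the $|c_I|$ for intervals of any one length sum to at most $\lambda$. Shifting a coefficient $\xi$ by $c$ changes its distribution by at most $|c|/(2\sigma)$. The total change is at most $(L+1)\lambda/(2\sigma)$.
\end{proof}

A \emph{block} of level $j\in\{0,\dots,L\}$ is a set $J=\{l,\dots,r\}\subseteq\{0,\dots,m\}$ of size $2^j$, where $2^j$ divides $l$. Let $J_j(z)$ be the block of level $j$ that contains $k$. For admissible $H$ define
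\[
u_{H,J}(x)=\begin{cases}H(l)-3|J|,&x<l,\\H(\min(x,r)),&x\ge l,\end{cases}\qquad
v_{H,J}(m-x)=\begin{cases}-H(\max(x,l)),&x\le r,\\-H(r)-3|J|,&x>r,\end{cases}
\]
and add a constant to each so that the empty bundle has value $0$. These are valuations with values at most $5|J|$.

With $u=u_{H,J}$ and $v=v_{H,J}$, define the \emph{discounts} relative to VCG prices:
\[e^A_{H,J}(x)=v(m)-v(m-x)-P_v(x),\qquad e^B_{H,J}(x)=u(m)-u(x)-Q_u(m-x).\]
They depend on the coins of the mechanism, and may equal $-\infty$.

\begin{lemma}\label{lem:discount}
Fix $H$, $J$ and $x_0\in\{0,\dots,m\}$, and let $e$ be either discount. With probability $1-O(\tau)$ over the coins, $\max_xe(x)\le\eta|J|$ and $e(x_0)\ge-\eta|J|$.
\end{lemma}
\begin{proof}
We treat $e^A$; the other case is symmetric. Let $d=\eta|J|$ and $f(x)=v(m)-v(m-x)$.

Give Alice the valuation $\max(0,f-d)$, so that $\OPT=v(m)$. If $e(x)>d$ for some $x$, she can make a positive profit. She then gets a bundle of positive value, and the welfare is at most $\OPT-d$.

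Next, assume $x_0\ge1$, since $e(0)=0$. Give Alice value $f(x_0)+d$ for $x_0$ or more items and $0$ for fewer, so that $\OPT=v(m)+d$. If $e(x_0)<-d$, she gets fewer than $x_0$ items, and again the welfare is at most $\OPT-d$.

By Markov's inequality, each of the two events has probability at most $\epsilon\OPT/d=O(\epsilon/\eta)$.
\end{proof}

\subsection{Precision Passes from Each Scale to the Next}

\begin{definition}
Let $J=J_j(z)$. Then $X_j(H,z)$ is the smallest maximizer of $e^A_{H,J}-\phi_z$ over $J$, and $Y_j(H,z)$ is the largest maximizer of $e^B_{H,J}-\phi_z$ over $J$.
\end{definition}

Informally, $X_j$ and $Y_j$ are the points at which Alice and Bob would like to divide the items. Probabilities below are over $F$, $z$ and the coins. An envelope argument shows that neither point is biased to one side of the target.

\begin{lemma}\label{lem:balance}
For every $j$, $\bigl|\Pr[X_j(F,z)>k]-\Pr[X_j(F,z)<k]\bigr|=O(\tau)$. The same holds for $Y_j(G,z)$.
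\end{lemma}
\begin{proof}
Condition on $F$ and on $J=J_j(z)=\{l,\dots,r\}$, and let $e=e^A_{F,J}$. By Lemma \ref{lem:discount}, with probability $1-O(\tau)$ we have $\max e\le\eta|J|$ and $e(l),e(r)\ge-\eta|J|$. Fix such coins. The target is still uniform over the $N|J|$ grid points of $[l,r+1)$.

Let $\Phi(z)=\max_{x\in J}(e(x)-\phi_z(x))$. This function is $\lambda$-Lipschitz, and $|\Phi(l)|,|\Phi(r+1)|\le\eta|J|$. Let $g(z)=\sign(X_j(F,z)-k)$. For a fixed integer $x$, the map $z\mapsto-\phi_z(x)$ is affine on $[k,k+1]$, with slope $\lambda\sign(x-k)$. Therefore
\[\Phi(z+\tfrac1N)-\Phi(z)\ge\tfrac\lambda Ng(z),\qquad\text{and, if $z\notin\mathbb Z$,}\qquad\Phi(z)-\Phi(z-\tfrac1N)\le\tfrac\lambda Ng(z).\]
Sum these inequalities, using the Lipschitz bound for the $|J|$ steps that end at an integer:
\[\sum_zg(z)\le\frac N\lambda\bigl(\Phi(r+1)-\Phi(l)\bigr)\le\sum_zg(z)+2|J| .\]
So the average of $g$ is at most $2\eta/\lambda+2/N=O(\tau)$ in absolute value. The same argument applies to $Y_j(F,z)$, and Lemma \ref{lem:hide} transfers the conclusion to $Y_j(G,z)$.
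\end{proof}

\begin{lemma}\label{lem:order}
If $j'\in\{j,j+1\}$ and $j'\le L$, then $X_{j'}(F,z)\le Y_j(G,z)$ with probability $1-O(\tau)$.
\end{lemma}
\begin{proof}
Let $J=J_j(z)=\{l,\dots,r\}$ and $J'=J_{j'}(z)$. Run the mechanism on $u=u_{G,J}$ and $v=v_{F,J'}$. Write $w(x)=u(x)+v(m-x)$, $e^A=e^A_{F,J'}$ and $e^B=e^B_{G,J}$. By the definition of the discounts, Alice gets $x_A$ items and Bob gets $m-x_B$, where $x_A$ maximizes $w+e^A$ and $x_B$ maximizes $w+e^B$. Feasibility says that $x_A\le x_B$.

On $J$ we have $w(x)=w(k)-\phi_z(x)$. Let $D=\min(z-l,r+1-z)$. We claim that
\begin{equation}\label{eq:outside}
\phi_z(x)\ge\lambda D\quad\text{and}\quad w(x)\le w(k)-\lambda D\qquad\text{for }x\notin J.
\end{equation}
The first inequality is immediate. For the second, moving from $l$ to $x<l$ costs Alice $3|J|$ and gains Bob at most $2|J|$. Moving from $r$ to $x>r$ gains Alice nothing and costs Bob at least $\frac12$. So $w(x)\le\max(w(l),w(r))-\frac12$. Since $\phi_z(l),\phi_z(r)\ge\lambda(D-1)$ and $\lambda\le\frac12$, the claim follows.

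With probability $1-O(\eta/\lambda+1/N)$ we have $\lambda D>4\eta|J|$. Also, apply Lemma \ref{lem:discount} for each fixed $(F,z)$. With probability $1-O(\tau)$, both discounts are at most $2\eta|J|$ everywhere and at least $-2\eta|J|$ at $k$.

Suppose all these events hold, and let $e$ be either discount. By \eqref{eq:outside}, both $w+e$ and $e-\phi_z$ are strictly smaller outside $J$ than at $k$. On $J$ they differ by a constant. So they have the same maximizers, all of which lie in $J$. Hence $X_{j'}(F,z)\le x_A\le x_B\le Y_j(G,z)$.
\end{proof}

\begin{lemma}\label{lem:exact}
$\Pr[X_L(F,z)\ne k]=O(\delta)$.
\end{lemma}
\begin{proof}
Abbreviate $X_j=X_j(F,z)$ and $Y_j=Y_j(G,z)$. Apply Lemmas \ref{lem:order} and \ref{lem:balance} alternately:
\begin{align*}
\Pr[X_{j+1}>k]&\le\Pr[Y_j>k]+O(\tau)\le\Pr[Y_j<k]+O(\tau)\\
&\le\Pr[X_j<k]+O(\tau)\le\Pr[X_j>k]+O(\tau).
\end{align*}
A block of level $0$ is a single point, so $X_0=k$. Thus $\Pr[X_L>k]=O(L\tau)=O(\delta)$. Lemma \ref{lem:balance} gives the same bound for $\Pr[X_L<k]$.
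\end{proof}

\subsection{From Precision to Many Menus}

\begin{proof}[Proof of Theorem \ref{thm:worst}]
Choose $\delta$ so that the probability in Lemma \ref{lem:exact} is at most $\frac1{32}$, and let $\delta_0=\delta^3$. Fix coins for which this probability, now over $F$ and $z$ only, is at most $\frac1{32}$. We obtain a deterministic truthful mechanism. Suppose that it communicates at most $C$ bits.

Let $v_F=v_{F,\{0,\dots,m\}}$, and let $P$ be the menu that it induces. The corresponding discount is $e=F-P$. Call a point $x\in\{0,\dots,m\}$ \emph{good} if $e(x')\le e(x)+\lambda|x'-x|$ for all $x'$. If $X_L(F,z)=k$, then $k$ is good. Call $F$ \emph{typical} if at most $N/16$ points are not good. By Markov's inequality, $F$ is typical with probability at least $\frac12$. Since $e(0)=0$, a good point has $P(x)\le F(x)+\lambda x\le3N$. This is below the cap in Lemma \ref{lem:menus}.

Consider the $N/2-1$ intervals $I=[2i,2i+2]\subseteq[0,m]$. All terms of $F$ except $\xi_I\Lambda_I$ are affine on $I$, so
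\[\xi_I=F(2i+1)-\tfrac12\bigl(F(2i)+F(2i+2)\bigr).\]
If all three points of $I$ are good, then replacing $F$ by $P$ on the right changes it by at most $\lambda$. In the present units, capped menus in one class of Lemma \ref{lem:menus} differ by at most $\omega$. So $\xi_I$ is within $\lambda+2\omega\le2\lambda$ of a number that depends only on $I$ and the class of $v_F$. Each point lies in at most two intervals. For typical $F$ this therefore happens for at least $N/2-1-N/8\ge N/4$ intervals.

Fix a class. The coefficients $\xi_I$ are independent, and each falls within $2\lambda$ of its prescribed number with probability at most $3\lambda/\sigma\le2^{-7}$. Take a union bound over sets of $N/4$ intervals. The probability that $F$ is typical and $v_F$ lies in this class is at most $2^{N/2}\cdot2^{-7N/4}=2^{-5N/4}$. Summing over the classes gives $2^C\cdot2^{-5N/4}\ge\frac12$, and so $C\ge N$.
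\end{proof}

\end{document}
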